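# Helicity and Floer homology for closed two-forms with zeros

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

This paper proves that the helicity of an exact 2-form on a 3-manifold is a topological invariant of its flow, with no hypothesis on the zeros of the form. Let $Y$ be a closed, connected, oriented 3-manifold with a volume form $\mu$. A closed 2-form $\omega=\iota_v\mu$ determines a volume-preserving vector field $v$. When $\omega=d\lambda$, its *helicity* is
$$\mathcal H(\omega)=\int_Y\lambda\wedge\omega .$$
Arnold [2] interpreted this number as an average linking number of orbits. He asked whether it is unchanged when two flows are conjugate by a volume-preserving homeomorphism. Edtmair and Seyfaddini [7] showed that it is when $v$ has no zeros. We answer the question in general.

**Theorem** *Let $\omega,\omega'$ be exact 2-forms of class $C^1$ on closed, connected, oriented 3-manifolds $Y,Y'$.*

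*(a) If $\omega$ and $\omega'$ are topologically equivalent (Definition 2.1.2), then $\mathcal H(\omega)=\mathcal H(\omega')$. In particular, this holds if their flows are conjugate by a homeomorphism preserving volume and orientation.*

*(b) The same is true of compactly supported exact 2-forms on 3-manifolds with a Euclidean end, such as $\mathbb R^3$.*

*(c) Suppose that $Y=S^3$, that $\mu$ has total mass one, and that the flow $\phi$ of $v$ is ergodic. For almost every $x$ the following holds. Let $T_n\to\infty$ be times with $\phi_{T_n}(x)\to x$, and let $K_n$ be the knot obtained by closing $\phi_{[0,T_n]}(x)$ with a short geodesic, perturbed if necessary. Then*
$$\lim_{N\to\infty}\ \limsup_{n\to\infty}\ \left|\frac{2}{N^2}\Big(\Upsilon_{K_n}\big(\tfrac{2N}{T_n}\big)-2\Upsilon_{K_n}\big(\tfrac{N}{T_n}\big)\Big)-\mathcal H(\omega)\right|=0,$$
*where $\Upsilon$ is the Ozsváth–Stipsicz–Szabó invariant from knot Floer homology.*

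### 1.1 Motivation

(A) FLOER THEORY FOR TWO-FORMS WITH ZEROS.

Lee's paper [15] belongs to Taubes's program of studying the flow of a closed 2-form $\omega$ through the Seiberg–Witten equations perturbed by $N\omega$, with $N$ large. The zeros of $\omega$ are the main obstacle to that program, and [15] was written to model a pair of Morse zeros of a harmonic form.

Two developments anticipated there have since been carried out. For mapping tori, where the form has no zeros, Seiberg–Witten Floer homology is periodic Floer homology [16]. For general 3-manifolds it is Heegaard Floer homology [14]. Both theories have yielded information about flows that survives topological conjugacy [5, 6], but only for forms without zeros.

If $\omega=d\lambda$ and $A_0$ is flat, the perturbed equations have the reducible solution $A_0+iN\lambda$. Its Chern–Simons–Dirac action is a constant multiple of $N^2\mathcal H(\omega)$. We recover a term of this size on the Heegaard Floer side, by a method that needs no local model at the zeros. This description is motivation only: no Seiberg–Witten equation is analyzed below.

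(B) ARNOLD'S QUESTION.

Gambaudo and Ghys [9] proved topological invariance for suspensions of area-preserving maps of the disc. Müller and Spaeth [20] treated further classes of flows, including those preserving a regular contact form. The theorem of [7] covers all smooth exact flows without zeros, and rests on the extension of the Calabi homomorphism to homeomorphisms. To my knowledge it is the most general earlier result.

The restriction in [7] is a real one. Nondegenerate zeros persist under perturbation, so an open set of fields is excluded. So is every compactly supported field on $\mathbb R^3$.

Arnold also asked whether helicity extends to flows that are merely continuous. This is answered in [7] for flows without rest points, and is not addressed here.

### 1.2 Outline and summary of results

- Section 2 fixes the notion of equivalence and a sequence of fine cubulations of $Y$.
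- Section 3 introduces a link invariant $D_t$, a second difference of $\Upsilon$. It changes by $O(t)$ under a band move and is almost zero on links of bridge number at most $1/t$. For links on a fixed surface it is close to $t^2/2$ times the self-linking number.
- Section 4 computes $D_t$ for links running along the dual graph of a cubulation.
- Section 5 proves a Weyl law: if $L/m$ approximates $\omega$, then $D_{N/m}(L)$ is close to $\frac12N^2\mathcal H(\omega)$. Part (c) follows.
- Section 6 approximates two equivalent flows by links that differ only in braids with few strands. Parts (a) and (b) follow.

The Appendix lists the facts from knot Floer homology that we use.

### 1.3 Methods and historical background

A volume-preserving flow may have no closed orbit [25], so one must work with long orbits closed up by short arcs. Gambaudo and Ghys [10] showed that the signature of such a knot recovers the helicity of an ergodic flow, and Baader [3] extended this to other concordance invariants. We borrow from [10] the device of cutting a knot apart by band moves.

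These results do not give topological invariance. A homeomorphism may turn the short closing arc into one that winds around nearby strands arbitrarily often, which changes the signature at leading order.

The winding involves only a small fraction of the strands, however. We therefore look for an invariant that cannot see a braid on few strands, however complicated, but still recovers helicity. The link spectral invariants of [5] behave this way for surface maps, and they suggested this formulation. Feller and Krcatovich [8] found that on closed $n$-braids $\Upsilon(t)$ is linear in the writhe for $t\le2/n$, up to a bounded error. We prove exact linearity in terms of the bridge number, using a theorem of Juhász, Miller and Zemke [12].

The bridge number is what lets us handle zeros. By Milnor's theorem [18] it is bounded by total curvature. The total curvature of an orbit is at most a constant times the elapsed time, no matter how close the orbit comes to a zero.

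### 1.4 Notation and conventions

Links are oriented and piecewise $C^2$, and $|L|$ is the number of components of $L$. Band moves respect orientations. A link contained in a ball is also regarded as a link in $S^3$. The reversed mirror image of a knot $J$ is $-J$.

The letter $C$ denotes positive constants. They may depend on the manifolds, the forms and the initial cubulations, but not on the link or on the parameters $t,q,m,N$. Further dependence is shown by a subscript.

## 2 Preliminaries

### 2.1 Flows of closed two-forms

Let $Y^\circ=\{\omega\ne0\}$. The oriented orbits of $v$ in $Y^\circ$ do not depend on $\mu$.

**2.1.1 Definition** A *flow box* is a subset of $Y^\circ$ identified, by a $C^1$ diffeomorphism, with $\Delta\times[0,1]$, where $\Delta$ is a closed disc, so that the vertical segments are positively oriented pieces of orbits. These segments are its *plaques*.

In a flow box, an invariant measure is the product of time along the plaques and a measure on $\Delta$, called its *transverse measure*. The transverse measure of $\mu$ is $|\omega|$.

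**2.1.2 Definition** A *topological equivalence* from $\omega$ to $\omega'$ is an orientation-preserving homeomorphism $h:Y\to Y'$ that maps $Y^\circ$ onto $Y'^\circ$, maps oriented orbits onto oriented orbits, and carries the transverse measure $|\omega|$ to $|\omega'|$.

A conjugacy preserving volume and orientation is an equivalence, because it preserves both time and volume.

We shall use the Richter–Tchakaloff theorem in the following form [4].

**2.1.3 Lemma** *Given finitely many integrable functions on a finite measure space and a subset of full measure, there is a finite positive combination of point masses in that subset which gives each function the same integral.*

### 2.2 Cubulations

Fix a smooth triangulation of $Y$. Cut each tetrahedron into four cubes, one at each vertex, parametrized in barycentric coordinates by
$$y\in[0,1]^3\longmapsto(1,y_1,y_2,y_3)/(1+y_1+y_2+y_3).$$
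The parametrizations agree on common faces up to isometries of the square. Subdividing every cube into $q^3$ equal cubes gives a cubulation $\mathcal Q_q$. Straight lines and curvature inside a cube always refer to these coordinates.

**2.2.1 Notation** The dual graph $G_q$ has a vertex for each cube and an oriented edge for each cooriented face. Thus 1-chains have the form $a=\sum a_ff$. The 2-chains of the dual cell complex are combinations of oriented edges $e$ of $\mathcal Q_q$, and $\partial e$ is the cycle of faces around $e$. We write $\|\cdot\|$ for the $\ell^1$ norm of a chain.

Choose a $C^1$ primitive $\lambda$ of $\omega$, and put $\omega_q=\sum_f(\int_f\omega)f$ and $\lambda_q=\sum_e(\int_e\lambda)e$. Then
$$\partial\lambda_q=\omega_q,\qquad \|\omega_q\|\le Cq,\qquad\|\lambda_q\|\le Cq^2. \tag{2.1}$$

**2.2.2 Definition** A curve is *generic* if it misses the edges of $\mathcal Q_q$ and is transverse to its faces. A generic link $L$ determines an integral 1-cycle $a(L)$, homologous to $L$, by intersection with the faces. Its *complexity* $k_c(L)$ in a cube $c$ is the number of points of $L\cap\partial c$ plus the total curvature of $L\cap c$.

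**2.2.3 Lemma** *Almost every orbit in $Y^\circ$ is generic. The total curvature of an orbit segment inside a cube is at most $C$ times its duration.*

*Proof.* For a face $f$, the map $f\times\mathbb R\to Y$, $(x,s)\mapsto\phi_s(x)$, is $C^1$. Its Jacobian vanishes where $v$ is tangent to $f$. By the area formula, the image of that set has measure zero, as does the image of $\partial f\times\mathbb R$. For the second claim, an orbit satisfies $|\ddot x|\le C|\dot x|$ in cube coordinates, so its unit tangent turns at rate at most $C$. □

## 3 A second difference of Upsilon

Throughout this section $0<t\le1$, and links in $Y$ are null-homologous over $\mathbb Z$.

### 3.1 Definition and formal properties

For a knot $K\subset Y$, let $\Upsilon_K$ be the function recalled in the Appendix, and set
$$D_t(K)=\Upsilon_K(2t)-2\Upsilon_K(t)+\Upsilon_K(0).$$
This vanishes on the unknot. By Appendix, point 2, a connected cobordism $\Sigma\subset Y\times[0,1]$ between knots $K,K'$ satisfies
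$$|D_t(K)-D_t(K')|\le-2t\chi(\Sigma). \tag{3.1}$$

**3.1.1 Definition** For a nonempty link $L$, let $D_t(L)$ be the infimum of $D_t(K)-2t\chi(\Sigma)$ over knots $K$ and connected oriented cobordisms $\Sigma\subset Y\times[0,1]$ from $K$ to $L$. Put $D_t(\emptyset)=0$.

Gluing two such cobordisms along $L$ and applying (3.1) shows that the infimum is finite. By (3.1) it also agrees with the earlier definition on knots. It is invariant under orientation-preserving diffeomorphisms. We usually omit the subscript $t$.

**3.1.2 Lemma** *(1) A band move changes $D$ by at most $2t$.*

*(2) If $J$ lies in a ball disjoint from $L$, then $|D(L\sqcup J)-D(L)-D(J)|\le4t|J|$.*

*Proof.* For (1), append the band to a cobordism, and note that band moves are reversible.

For (2), first let $J$ be a knot. Summing a cobordism with $J$ along an arc, and using Appendix, point 3, gives $D(L\#J)\le D(L)+D(J)$. Apply this again with $-J$. Since $L\#J\#-J$ is concordant to $L$, equality holds. In general, fuse $J$ to a knot by $|J|-1$ band moves, and join that knot to $L$ by one more. If $L$ is empty, the same computation applies with the fused knot itself. □

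Suppose that $L$ meets the boundary of a ball $B$ transversely in $2n$ points. A *closing system* is a set of $n$ disjoint arcs on $\partial B$, each joining an entry point to an exit point. Adding these arcs to $L\cap B$ gives a link in $S^3$, its *closure*.

**3.1.3 Lemma** *Let $L,L'$ agree outside $B$, and let $J,J'$ be the closures of $L\cap B$ and $L'\cap B$ by the same closing system. Then*
$$|D(L)-D(L')-D(J)+D(J')|\le Ct\,(n+|J|+|J'|).$$

*Proof.* Band moves along the $n$ arcs turn $L$ and $L'$ into split unions $L_0\sqcup J$ and $L_0\sqcup J'$, with the same $L_0$. Apply Lemma 3.1.2. □

### 3.2 Links of small bridge number

**3.2.1 Proposition** *If a knot $K\subset S^3$ has bridge number at most $b$, then $\Upsilon_K$ is linear on $[0,2/b]$. Consequently, a link $J\subset S^3$ of bridge number at most $b\le1/t$ satisfies $|D_t(J)|\le2tb$.*

*Proof.* We use the notation of the Appendix. Write the differential of $CFK^\infty(K)$ as $\partial_0+\partial_1$, where $\partial_0$ preserves $i$, and $\partial_1$ lowers $i$ by at least one without raising $j$. By Appendix, point 5, there is a filtered basis $x_0,y_1,z_1,y_2,z_2,\dots$ over $\mathbb F[U^{\pm1}]$, at level $i=0$, with
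$$\partial_0x_0=0,\qquad\partial_0y_r=z_r,\qquad j(y_r)-j(z_r)\le b-1.$$
Let $H$ be the $U$-equivariant map that sends $z_r$ to $y_r$ and kills the other basis elements. Let $\iota_0,\pi_0$ be the inclusion of and projection to $\mathbb F[U^{\pm1}]x_0$. Then $\partial_0H+H\partial_0=1+\iota_0\pi_0$.

The homological perturbation lemma gives mutually inverse homotopy equivalences
$$\iota=\sum_{k\ge0}(H\partial_1)^k\iota_0,\qquad\pi=\sum_{k\ge0}\pi_0(\partial_1H)^k$$
between $CFK^\infty(K)$ and $\mathbb F[U^{\pm1}]x_0$. The sums are finite, because each term lowers $i$ and the complex is finite-dimensional in each degree. The induced differential on $\mathbb F[U^{\pm1}]x_0$ vanishes by parity.

Now $\partial_1$ lowers the filtration $f_s$ by at least $1-s/2$, while $H$ raises it by at most $s(b-1)/2$. If $s\le2/b$, neither $\iota$ nor $\pi$ raises $f_s$. Hence $\Upsilon_K(s)=M(x_0)-s\,j(x_0)$ for these $s$.

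Finally, put $J$ in bridge position with at most $b$ bridges. A band move between adjacent bridges of different components, made after a half twist if the orientations require it, does not increase the number of bridges. So fewer than $b$ moves give a knot of bridge number at most $b$. For that knot $D_t=0$, since $2t\le2/b$. □

### 3.3 Links on a fixed surface

For a framed link with push-off $L^+$, put $\operatorname{sl}(L)=\operatorname{lk}(L,L^+)$ and
$$E(L)=D_t(L)-\tfrac12t^2\operatorname{sl}(L).$$

By a *banded surface* we mean an oriented surface made of finitely many discs glued along disjoint segments of their boundaries. Some further boundary segments may be distinguished. A link or tangle is *carried with weight $n$* if it is a union of disjoint arcs in the discs, with ends on the segments, and crosses each segment at most $n$ times, always in the same direction. It is framed by the positive normal of the surface.

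**3.3.1 Lemma** *If $J$ is carried with weight $n$ by a banded surface $S\subset S^3$, then $|E(J)|\le C_S\,tn$.*

*Proof.* Step 1. By Appendix, point 4, $\Upsilon_{T(p,p+1)}(s)$ differs from $-\frac12p(p-1)s+\frac14p^2s^2$ by at most $ps/2$. The closure $T(p,p)$ of the full twist $\Delta_p^2$ is $p-1$ band moves away from $T(p,p+1)$. Therefore
$$D(T(p,p))=\tfrac12t^2p^2+O(tp). \tag{3.2}$$

Step 2. Let $\beta_{p,r}$ be the positive braid in which $p$ parallel strands cross over $r$ parallel strands, with $p,r\le n$. It is conjugate to $\beta_{r,p}$, and
$$\Delta^2_{p+r}=(\Delta_p^2\otimes\Delta_r^2)\,\beta_{p,r}\,\beta_{r,p}.$$
Use Lemma 3.1.3 to replace each of the four factors on the right by a trivial braid. An unlink with $k$ components has $|D|\le2tk$. So (3.2) shows that the closure of $\beta_{p,r}$ has $D=\frac12t^2pr+O(tn)$. Its mirror image has the opposite value up to $O(tn)$, as one sees by fusing to a knot.

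Step 3. Thicken the segments of $S$ to bands. Isotope $S$ so that it projects to the plane by an orientation-preserving immersion whose only overlaps are crossings of bands. This is possible because $S$ is oriented, and a full twist in a band can be traded for a curl. The surface framing is then the blackboard framing, so $\operatorname{sl}(J)$ is the writhe.

Each crossing of bands contributes a block $\beta_{p,r}$ or its mirror image, of writhe $\pm pr$. Replace these blocks by trivial braids, one at a time. By Lemma 3.1.3 and Step 2, each replacement changes $D$ by $\frac12t^2$ times the change in writhe, up to $O(tn)$. What remains is an unlink with at most $C_Sn$ components. □

**3.3.2 Lemma** *Let $S,S'$ be banded surfaces in a ball $B\subset Y$, meeting $\partial B$ in the same oriented segments. Let $L,L'$ be framed links that agree outside $B$, and are carried inside $B$ with weight $n$ by $S,S'$ respectively. Then $|E(L)-E(L')|\le C_{S,S'}\,tn$.*

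*Proof.* Choose a disc in $\partial B$ that has all the segments on its boundary. Put it on the side of each segment that makes its unions with $S$ and with $S'$ oriented. Entry and exit points are equal in number, so they can be matched by disjoint chords of this disc. The resulting closures $J,J'$ are carried by two fixed banded surfaces in $S^3$, and Lemma 3.3.1 applies to them.

We also have $\operatorname{sl}(L)-\operatorname{sl}(L')=\operatorname{sl}(J)-\operatorname{sl}(J')$. Indeed, in general position the left side is $\operatorname{lk}(Z,L^+)+\operatorname{lk}(L',Z^+)$, where $Z=L-L'$ is a cycle in $B$. These numbers can be computed with 2-chains in $B$, so they do not depend on what lies outside. Now apply Lemma 3.1.3. □

## 4 Lattice links

### 4.1 Construction

In each face of $\mathcal Q_q$ choose a short oriented segment through the center, parallel to a side. In each cube choose a piecewise linear disc meeting the boundary of the cube exactly in its six segments. We take the discs from a fixed finite list of models, arranged so that their union is an oriented banded surface $S_q$. Such a choice exists for any choice of oriented segments. The lengths of the segments do not affect the isotopy class.

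The graph $G_q$ is a spine of $S_q$. Let $a$ be an integral 1-cycle that is null-homologous in $Y$. Mark $|a_f|$ points on the segment in $f$, with the sign of $a_f$. In each disc, join entry points to exit points by disjoint chords, according to a fixed rule. This gives a framed link $L_q(a)$ carried by $S_q$.

We use chords that are straight in a convex polygonal model of the disc, so that each has total curvature at most $C$ in its cube.

Write $E_q(a)=E(L_q(a))$. The self-linking number of $L_q(a)$ is the value of the Seifert form of $S_q$,
$$\theta_q(a)=\operatorname{lk}(a,a^+).$$
This is a quadratic form, and it extends to real null-homologous cycles.

### 4.2 The error term

**4.2.1 Lemma** *For every integral 2-chain $\xi$,*
$$|E_q(a+\partial\xi)-E_q(a)|\le Ct\,(\|a\|+\|\xi\|).$$

*Proof.* Add the terms $\xi_e\,\partial e$ one at a time. Every intermediate cycle has coefficient at most $n_f=|a_f|+\sum_{e\subset f}|\xi_e|$ on $f$, in absolute value.

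The step belonging to $e$ changes the link only inside the ball $B_e$ formed by the cubes around $e$. The pairs $(B_e,S_q\cap B_e)$ fall into finitely many types, independently of $q$. By Lemma 3.3.2 the step changes $E$ by at most $Ct\sum_{f\subset B_e}n_f$. Each face lies in boundedly many of the balls $B_e$, so the sum over $e$ gives the claim. □

Applied directly, this lemma gives an error of the same order as the term we want to compute. We gain a small factor by passing to a coarser cubulation, as in the Federer–Fleming deformation theorem.

Let $q=Rr$ with $R$ odd. A cycle $a$ on $G_q$ determines a cycle $\bar a$ on $G_r$, by summing its coefficients over each coarse face.

**4.2.2 Proposition** *If $\bar a=\partial\xi$ for an integral 2-chain $\xi$ of $\mathcal Q_r$, then*
$$|E_q(a)|\le C_R\,t\|a\|+Ct\|\xi\|,$$
*where the second constant does not depend on $R$.*

*Proof.* Since $R$ is odd, each edge of $G_r$ corresponds to a straight path in $G_q$ joining the central fine cubes of two adjacent coarse cubes. Let $\iota$ be the resulting map on 1-chains.

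For each fine cube $u$, choose a path $p_u$ in $G_q$ from $u$ to the central fine cube of its coarse cube, staying in that coarse cube. For a fine face $f$ leading from $u$ to $u'$, put
$$z_f=f+p_{u'}-p_u-\iota\bar f.$$
Here $\bar f$ is the coarse face containing $f$, or zero if there is none. Then $z_f$ is a cycle in the rectangular grid formed by at most two coarse cubes. So it bounds an integral 2-chain of norm at most $C_R$.

Because $a$ is a cycle, $\sum a_fz_f=a-\iota\bar a$. Lemma 4.2.1 gives
$$|E_q(a)-E_q(\iota\bar a)|\le C_Rt\|a\|.$$

Choose $S_r$ to have the same oriented segments as $S_q$ at the centers of the coarse faces. The links $L_q(\iota\bar a)$ and $L_r(\bar a)$ then meet the coarse faces in the same way. Exchange their tangles one coarse cube at a time. By Lemma 3.3.2,
$$|E_q(\iota\bar a)-E_r(\bar a)|\le C_Rt\|a\|.$$
Finally, Lemma 4.2.1 for $\mathcal Q_r$, starting from the zero cycle, gives $|E_r(\bar a)|\le Ct\|\xi\|$. □

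### 4.3 The main term

**4.3.1 Lemma** *As $q\to\infty$, $\theta_q(\omega_q)\to\mathcal H(\omega)$.*

*Proof.* Fix a metric on $Y$. Since only finitely many models occur, we may take $G_q$ and its push-off $G_q^+$ to have edges of length at most $C/q$, and to be at distance at least $3\kappa/q$ from each other, for a fixed $\kappa>0$.

Regard $\omega_q$ as a 1-current on $G_q$. For a smooth 1-form $\zeta$, approximate $\zeta$ on each cube $c$ by the differential of an affine function. Stokes' theorem then shows that the contribution of $c$ to $\int_{\omega_q}\zeta$ is $\int_c\zeta\wedge\omega+O(q^{-4})$. Thus $\omega_q$ converges weakly to $\omega$, and so does its push-off.

Smooth both currents by averaging over a finite-dimensional family of diffeomorphisms that move points by at most $\kappa/q$. We obtain exact 2-forms $W_q,W_q^+$ with disjoint supports, and
$$\theta_q(\omega_q)=\int_Yd^{-1}W_q\wedge W_q^+,$$
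where $d^{-1}$ gives the coexact primitive.

The original currents have mass $O(q^{-3})$ in each ball of radius $1/q$. So $W_q$ and $W_q^+$ are uniformly bounded, and both converge weakly in $L^2$ to $\omega$. The operator $d^{-1}$ is compact on $L^2$, and the lemma follows. □

## 5 The Weyl law

### 5.1 Straightening a link

**5.1.1 Lemma** *There is a constant $C_0$ with the following property. Let $L$ be a generic null-homologous link with $k_c(L)\le k$ for every cube of $\mathcal Q_q$. If $C_0kt\le1$, then*
$$|D_t(L)-D_t(L_q(a(L)))|\le Cq^3.$$

*Proof.* Suppose that $L$ crosses a face at two points with opposite signs. Join them by a path in the face, made of at most two straight segments and missing the other crossing points. A band move along this path, in a thin collar of the face, removes both points. Continue until all crossings of each face have the same sign.

Next drag the remaining points, one at a time, along paths of the same kind to the marked points of §4.1. This is an isotopy.

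Each of these operations adds a bounded amount of total curvature to the two adjacent cubes. There are at most $Ck$ operations per cube. We obtain a link $L_1$ that meets the faces exactly as $L_q(a(L))$ does, with
$$k_c(L_1)\le Ck,\qquad|D(L)-D(L_1)|\le Ctkq^3.$$

Now replace the tangle of $L_1$ by that of $L_q(a(L))$, one cube at a time. For the closing system use chords in a piecewise linear disc on the boundary of the cube, as in Lemma 3.3.2, taken from a finite list of models. Both closures have total curvature at most $Ck$ in cube coordinates.

By Milnor's theorem [18], the bridge number of a link in $\mathbb R^3$ is at most its total curvature divided by $2\pi$. So both closures have bridge number at most $C_0k\le1/t$, for a suitable $C_0$. By Proposition 3.2.1 and Lemma 3.1.3, each replacement changes $D$ by at most $Ctk\le C$. There are at most $Cq^3$ cubes. □

### 5.2 Recovering the helicity

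**5.2.1 Definition** A generic null-homologous link $L$ is a *$(q,\epsilon,m,\Lambda)$-approximation* of $\omega$ if $m\ge1/\epsilon$ and
$$\|a(L)/m-\omega_q\|\le\epsilon,\qquad k_c(L)\le\Lambda m/q^2\quad\text{for all cubes }c.$$

**5.2.2 Theorem** *Fix $\Lambda,\eta>0$. For every sufficiently large $N$ there are $q$ and $\epsilon\in(0,1/N]$ such that every $(q,\epsilon,m,\Lambda)$-approximation $L$ of $\omega$ satisfies*
$$\left|D_{N/m}(L)-\tfrac12N^2\mathcal H(\omega)\right|\le\eta N^2.$$

*Proof.* Let $R$ be an odd integer, to be fixed below. Let $q=Rr$ be the least multiple of $R$ with $q^2\ge C_0\Lambda N$. For large $N$ we have $q^2\le2C_0\Lambda N$. Put $t=N/m$ and $a=a(L)$. The hypothesis of Lemma 5.1.1 holds with $k=\Lambda m/q^2$.

By (2.1), $\|a\|\le Cmq$. The cycle $\bar a$ is an integral boundary, and $\|\bar a-m\,\partial\lambda_r\|\le\epsilon m$. The equation $\partial\xi=\bar a$ therefore has a real solution within $C_r\epsilon m$ of $m\lambda_r$. Its integral solutions form a full lattice in the affine space of real solutions, so there is an integral solution within a further distance $C_r$. Since $m\ge1/\epsilon$, for small $\epsilon$ this gives
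$$\|\xi\|\le Cmr^2=Cmq^2/R^2.$$

Lemma 5.1.1 and Proposition 4.2.2 now yield
$$\left|D_t(L)-\tfrac12N^2\theta_q(a/m)\right|\le Cq^3+C_RNq+C\,Nq^2/R^2. \tag{5.1}$$

Choose $R$ so that the last term is at most $\eta N^2/4$. The first two terms are $O(N^{3/2})$, so their sum is at most $\eta N^2/4$ for large $N$. By Lemma 4.3.1, $|\theta_q(\omega_q)-\mathcal H(\omega)|\le\eta/2$ for large $N$. Finally, choose $\epsilon$ so small that $|\theta_q(a/m)-\theta_q(\omega_q)|\le\eta/2$. □

*Proof of part (c) of the Theorem.* For almost every $x$, the orbit is generic for all $q$, and $x$ lies in the interior of a cube for all $q$. By Birkhoff's theorem, for almost every $x$ the signed and unsigned crossing rates through each face $f$ are $\int_f\omega$ and $\int_f|\omega|\le Cq^{-2}$. The fraction of time spent in each cube is its volume, which is $O(q^{-3})$.

By Lemma 2.2.3, there is a $\Lambda$ depending only on $\omega$ such that, for any $q$ and $\epsilon$, the knot $K_n$ is a $(q,\epsilon,T_n,\Lambda)$-approximation for all large $n$. Apply Theorem 5.2.2, noting that $\Upsilon_K(0)=0$ in $S^3$. □

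## 6 Topological invariance

Let $h:Y\to Y'$ be a topological equivalence from $\omega$ to $\omega'$. Fix cubulations of both manifolds.

### 6.1 Approximating both flows at once

**6.1.1 Proposition** *There is a constant $\Lambda$ with the following property. For any $q,q'$ and $\epsilon>0$, there are a number $m$ and links $L,L''\subset Y$ and $L'\subset Y'$ such that:*

1. *$L$ is a $(q,\epsilon,m,\Lambda)$-approximation of $\omega$, and $L'$ is a $(q',\epsilon,m,\Lambda)$-approximation of $\omega'$.*
2. *There is an orientation-preserving diffeomorphism from $(Y,L'')$ to $(Y',L')$.*
3. *$L$ and $L''$ agree outside finitely many disjoint balls. Inside these balls both are braids, with at most $\epsilon m$ strands in total.*

*Proof.* We use $h$ to identify orbit segments of the two flows.

STEP 1. FINITELY MANY ERGODIC MEASURES. Consider the following finite list of *statistics* of an orbit segment:

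- the signed and unsigned numbers of crossings of each face of either cubulation;
- the time spent in each cube of either cubulation, measured by the flow on that manifold.

An invariant measure on $Y^\circ$ corresponds to an invariant measure on $Y'^\circ$ with the same transverse measure. It assigns a *mean* to each statistic, namely the signed or unsigned transverse measure of the face, or the measure of the cube. For the volume measure these means are finite, and by Definition 2.1.2 they are the fluxes and volumes of $\omega$ and $\omega'$.

Take the ergodic decomposition of $\mu|_{Y^\circ}$. By Lemma 2.2.3, almost every component is concentrated on orbits that are generic for both cubulations. Lemma 2.1.3 gives a finite positive combination $\nu=\sum_j\rho_j\nu_j$ of distinct such components with the same means as the volume measure.

STEP 2. BOXES. Call a flow box *straight* if it lies in the interior of a cube and consists of the orbit segments through a round planar disc transverse to the flow, cut off by two planes parallel to that disc. We call this disc its *middle disc*. The linear function vanishing on the middle disc serves as a height.

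For each $\nu_j$ that is not carried by a periodic orbit, choose a non-periodic point $x_j$ in its support. We take these points distinct, with $x_j$ and $h(x_j)$ in the interiors of cubes. The transverse measure of $\nu$ has no atom at $x_j$, since a finite invariant measure gives no mass to a non-periodic orbit in $Y^\circ$.

Choose straight boxes $P_j$ about $x_j$ and $Q_j$ about $h(x_j)$ so that:

- the $P_j$ are disjoint, and $h^{-1}(Q_j)\subset\operatorname{int}P_j$;
- each plaque of $P_j$ contains the preimage of at most one plaque of $Q_j$;
- the side walls of all the boxes have transverse $\nu$-measure zero;
- the total transverse $\nu$-measure of the $P_j$ is less than $\epsilon'=\min(\epsilon/2,\,q^{-2},\,q'^{-2})$.

For the second condition, first fix a straight box $Q$ about $h(x_j)$. Then choose $P_j$ with $h(P_j)\subset Q$, and finally choose $Q_j$ as a smaller box in $Q$. Add to the list of statistics the number of passages through each $P_j$.

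STEP 3. CLOSING UP. By ergodicity and recurrence, the first-return arcs to the middle disc of $Q_j$ tile $\nu_j$-almost every orbit. So the mean of a statistic for $\nu_j$ is its integral over these arcs against the transverse measure. A periodic $\nu_j$ is a multiple of its orbit.

Apply Lemma 2.1.3 again. We obtain finitely many curves $\gamma_l$ with weights $w_l>0$, each a periodic orbit or a first-return arc, whose weighted statistics equal the means for $\nu$. We may assume that they avoid the side walls, and that curves belonging to different $\nu_j$ lie on different orbits. Distinct $\gamma_l$ then meet at most at endpoints. The total weight of the arcs is less than $\epsilon'$.

Close each arc in $Q_j$ by a *jump*. This is a strictly ascending polygonal path with at most two segments, running from its last plaque just below the middle disc to its first plaque just above it. For jumps in general position we get a link $\Gamma'\subset Y'$ that is a braid in every $Q_j$. Closing the same arcs by jumps across the middle discs of the $P_j$ gives a link $\Gamma\subset Y$.

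The links $\Gamma$ and $h^{-1}(\Gamma')$ agree outside the $P_j$. Inside $P_j$, the set $h^{-1}(Q_j)$ is the region between two continuous graphs over a topological disc. The height of $Q_j$ pulls back to a continuous function that increases along each plaque. Hence a homeomorphism of $P_j$, preserving plaques and fixing the boundary, makes every strand of $h^{-1}(\Gamma')$ strictly ascending. A further homeomorphism, preserving heights and fixing the boundary, makes this braid piecewise $C^2$.

We obtain a link $\Gamma''\subset Y$ that agrees with $\Gamma$ outside the $P_j$ and is a braid inside them. The pairs $(Y,\Gamma'')$ and $(Y',\Gamma')$ are related by an orientation-preserving homeomorphism. By [19] they are related by an orientation-preserving diffeomorphism, after corners are smoothed.

STEP 4. CABLING. The jumps cross no faces, so $\sum_lw_l\,a(\Gamma_l)=\omega_q$. In particular $\sum_lw_l[\Gamma_l]=0$ in $H_1(Y;\mathbb R)$. This is a rational linear condition on the weights, so we may perturb them to rational numbers while preserving it. Choose $m\ge1/\epsilon$ such that each $mw_l$ is an integer and $\sum_lmw_l[\Gamma_l]=0$ in $H_1(Y;\mathbb Z)$.

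Frame $\Gamma$ and $\Gamma''$ so that the framings agree outside the $P_j$, and transfer the framing of $\Gamma''$ to $\Gamma'$. Replace the $l$-th component of each link by $mw_l$ close parallel copies. Call the results $L,L'',L'$. They are null-homologous, and claims 2 and 3 hold.

The flux conditions in claim 1 hold if the perturbation of the weights is small. In a cube of $\mathcal Q_q$, the weighted number of boundary crossings of $\Gamma$ is $O(q^{-2})$. By Lemma 2.2.3 its weighted total curvature is $O(q^{-3})$ from the orbit segments and $O(\epsilon')$ from the jumps. Sufficiently close parallel copies obey the same bounds. Thus $k_c(L)\le\Lambda m/q^2$ with $\Lambda$ independent of $q$ and $\epsilon$. The same argument applies to $L'$. □

### 6.2 Proof of parts (a) and (b)

Let $\eta>0$, and take $\Lambda$ from Proposition 6.1.1. Choose $N$ so large that Theorem 5.2.2 applies to both $\omega$ and $\omega'$. It provides $q$, $q'$ and a common $\epsilon\le1/N$. Take $m,L,L',L''$ from Proposition 6.1.1, and put $t=N/m$.

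By claim 2, $D_t(L'')=D_t(L')$. By claim 3, $L$ and $L''$ differ in disjoint balls, in which they are braids on $n_j$ strands with
$$\sum_jn_j\le\epsilon m\le1/t.$$
The closure of a braid on $n_j$ strands has bridge number at most $n_j$. Proposition 3.2.1 and Lemma 3.1.3 therefore give
$$|D_t(L)-D_t(L'')|\le Ct\sum_jn_j\le C.$$
Together with Theorem 5.2.2, this shows that
$$\tfrac12N^2\,|\mathcal H(\omega)-\mathcal H(\omega')|\le2\eta N^2+C.$$
Let $N\to\infty$ and then $\eta\to0$. This proves (a).

For (b), a manifold with a Euclidean end is a closed manifold with one point removed. A compactly supported exact 2-form has a compactly supported primitive, since $H^1(S^2;\mathbb R)=0$. So it extends by zero to an exact form on the closed manifold, with the same helicity. An equivalence extends to the one-point compactifications, and (a) applies. □

## Appendix: Review of knot Floer homology

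We work over $\mathbb F=\mathbb Z/2$.

1. Let $K\subset Y$ be a null-homologous knot. Write $CFK^\infty(K)$ for the sum of its knot Floer complexes [22] over all torsion $\mathrm{Spin}^c$ structures. This is a finitely generated free complex over $\mathbb F[U^{\pm1}]$, with Maslov grading $M$ and two filtrations $i,j$. The variable $U$ lowers $M$ by two and each filtration by one. The graded bifiltered homotopy type is an invariant of $(Y,K)$.

   Its homology is the corresponding summand of $HF^\infty(Y)$. This is nonzero, by the isomorphism with Seiberg–Witten Floer homology [14] and the nonvanishing theorem of [13, §35.1].

   For $s\in[0,2]$ and a chain $c$, let $f_s(c)$ be the maximum of $(1-s/2)\,i+(s/2)\,j$ over the terms of $c$. Define
   $$\Upsilon_K(s)=\max_c\,\big(M(c)-2f_s(c)\big),$$
   where $c$ runs over homogeneous cycles that are not boundaries. For $Y=S^3$ this is the invariant of [21], in the form given in [17]. See [1] for rational homology spheres. It is constant in $s$ for the unknot.

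2. A connected oriented cobordism of genus $g$ in $Y\times[0,1]$ from $K$ to $K'$ induces a chain map $CFK^\infty(K)\to CFK^\infty(K')$. This map is an isomorphism on homology, preserves $M$, does not raise $i$, and raises $j$ by at most $g$. It is the map of [23] for the decoration whose $\mathbf w$-region is a strip. The stated properties are the grading formulas and the reduction to three-manifold cobordism maps in [24]; compare [11]. Applying this in both directions gives
   $$|\Upsilon_K(s)-\Upsilon_{K'}(s)|\le sg.$$

3. For $J\subset S^3$ one has $\Upsilon_{-J}=-\Upsilon_J$, and $\Upsilon_J$ does not depend on the orientation of $J$ [21]. The Künneth formula [22, §7] gives $\Upsilon_{K\#J}\ge\Upsilon_K+\Upsilon_J$, by tensoring cycles. Applying it again with $-J$ and using point 2 gives equality.

4. For the positive torus knot $T(p,p+1)$ and $k=\lfloor ps/2\rfloor$, one has [21, Proposition 6.3]
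   $$\Upsilon_{T(p,p+1)}(s)=-k(k+1)-\tfrac12p(p-1-2k)s.$$

5. For $K\subset S^3$, the complex at level $i=0$, filtered by $j$, has a homogeneous filtered basis consisting of one generator of its homology and pairs $y_r,z_r$ with $\partial_0y_r=z_r$. The positive numbers among the $j(y_r)-j(z_r)$ are the orders of the torsion summands of $HFK^-(K)$. Juhász, Miller and Zemke [12] proved that these orders are at most the bridge number of $K$ minus one.

## References

[1] A. Alfieri, D. Celoria, A. Stipsicz, *Upsilon invariants from cyclic branched covers*, Studia Sci. Math. Hungar. **58** (2021).

[2] V. I. Arnold, *The asymptotic Hopf invariant and its applications*, Selecta Math. Soviet. **5** (1986), 327–345.

[3] S. Baader, *Asymptotic concordance invariants for ergodic vector fields*, Comment. Math. Helv. **86** (2011).

[4] C. Bayer, J. Teichmann, *The proof of Tchakaloff's theorem*, Proc. Amer. Math. Soc. **134** (2006).

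[5] D. Cristofaro-Gardiner, V. Humilière, C. Y. Mak, S. Seyfaddini, I. Smith, *Quantitative Heegaard Floer cohomology and the Calabi invariant*, Forum Math. Pi **10** (2022).

[6] D. Cristofaro-Gardiner, V. Humilière, S. Seyfaddini, *Proof of the simplicity conjecture*, Ann. of Math. **199** (2024).

[7] O. Edtmair, S. Seyfaddini, *A universal extension of helicity to topological flows*, preprint, 2025.

[8] P. Feller, D. Krcatovich, *On cobordisms between knots, braid index, and the Upsilon-invariant*, Math. Ann. **369** (2017).

[9] J.-M. Gambaudo, É. Ghys, *Enlacements asymptotiques*, Topology **36** (1997).

[10] J.-M. Gambaudo, É. Ghys, *Signature asymptotique d'un champ de vecteurs en dimension 3*, Duke Math. J. **106** (2001).

[11] M. Hedden, K. Raoux, *Knot Floer homology and relative adjunction inequalities*, Selecta Math. **29** (2023).

[12] A. Juhász, M. Miller, I. Zemke, *Knot cobordisms, bridge index, and torsion in Floer homology*, J. Topol. **13** (2020).

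[13] P. Kronheimer, T. Mrowka, *Monopoles and Three-Manifolds*, Cambridge University Press, 2007.

[14] Ç. Kutluhan, Y.-J. Lee, C. H. Taubes, *HF = HM, I–V*, Geom. Topol. **24** (2020).

[15] Y.-J. Lee, *Seiberg–Witten equations on three-manifolds with Euclidean ends*, arXiv preprint, 1997; version of February 2002.

[16] Y.-J. Lee, C. H. Taubes, *Periodic Floer homology and Seiberg–Witten–Floer cohomology*, J. Symplectic Geom. **10** (2012).

[17] C. Livingston, *Notes on the knot concordance invariant Upsilon*, Algebr. Geom. Topol. **17** (2017).

[18] J. Milnor, *On the total curvature of knots*, Ann. of Math. **52** (1950).

[19] E. Moise, *Affine structures in 3-manifolds, VIII*, Ann. of Math. **59** (1954).

[20] S. Müller, P. Spaeth, *Helicity of vector fields preserving a regular contact form and topologically conjugate smooth dynamical systems*, Ergodic Theory Dynam. Systems **33** (2013).

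[21] P. Ozsváth, A. Stipsicz, Z. Szabó, *Concordance homomorphisms from knot Floer homology*, Adv. Math. **315** (2017).

[22] P. Ozsváth, Z. Szabó, *Holomorphic disks and knot invariants*, Adv. Math. **186** (2004).

[23] I. Zemke, *Link cobordisms and functoriality in link Floer homology*, J. Topol. **12** (2019).

[24] I. Zemke, *Link cobordisms and absolute gradings on link Floer homology*, Quantum Topol. **10** (2019).

[25] *A smooth counterexample to the Hamiltonian Seifert conjecture in dimension four*, arXiv:2612.39742.
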